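# Can Cooperation Survive Private Payoff Shocks? A Folk Theorem with Private Monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general folk theorems for repeated games with private monitoring and no communication make players indifferent about punishing, and then tell them how to break the tie. Small private payoff shocks break such ties regardless of what the players have seen. This paper shows that a folk theorem holds nonetheless for two players with a public randomization device. Every interior feasible payoff above the pure-action minmax is attained when players are patient and shocks are small and bounded. Monitoring must satisfy a rank condition, which allows arbitrary noise and correlation and is generic when each signal is a noisy reading of the opponent's action. The obstacle is information attrition, in the sense of Strulovici (2020): a player acts on a signal only if later behavior can vindicate him, and the evidence needed for this gets used up. The equilibrium overcomes it by making each act of testimony produce new evidence.

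## 1 Introduction

### 1.1 Private Testimony

In a repeated game with private monitoring, a player who receives a bad signal is its only witness. Cooperation requires him to act on it, although it has no effect on what any current action costs or yields. The standard solution is to make the witness indifferent between punishing and forgiving, and to ask him to punish more often after bad signals.

Suppose now that payoffs are subject to small private shocks, as in Harsanyi (1973). An indifferent player then follows his shock and disregards his signal. Bhaskar (1998, 2000) raised this objection. To our knowledge, it has remained open whether any folk theorem withstands it when players cannot talk and monitoring is neither almost perfect nor almost public. This paper proves one.

### 1.2 Information Attrition

Strulovici (2020) studies agents who report in turn on a fact in which they have no direct stake. Such an agent can be kept truthful only by the prospect that later agents will report correlated evidence. If reports use up evidence and the supply is limited, incentives unravel. This includes the case of witnesses who observe evidence for free but have private preference shocks. If evidence is reproducible, truthfulness can be obtained by rewarding reports that are later vindicated.

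A repeated game with shocks poses the same problem. Player 1 acts on his signal about period $t$ only if it helps him predict player 2's behavior. Player 2 must therefore act on his own recollection of period $t$. This requires player 1 to act on period $t$ once more, and so on. Yet period $t$ gave each player a single observation, and every use discloses part of it.

### 1.3 Core Argument

The players can make their evidence reproducible. Consider the prisoner's dilemma, with actions labeled 0 and 1. To record a bit, a player randomizes for $K-1$ periods and then chooses the action that makes the parity of his $K$ actions equal to the bit. We call this record a *digit*. It has three properties.

- It is hidden. When $K$ is large, the opponent's noisy signals tell him almost nothing about the parity.
- It is verifiable. The opponent can still form an unbiased estimate of the parity, with a large variance, and reward the writer on that basis.
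- It creates evidence. Each of the $K$ actions, taken alone, is a fresh coin toss, so the opponent's signal about it predicts something that the writer knows.

Now let both players copy their observations of period $t$ into digits. Neither learns the other's copy, so each copy can be scored against the other, and period $t$ is never needed again. The scores depend on observations made while the digits were written. These are copied and scored in their turn.

### 1.4 Analytical Challenge: Regress and Exact Indifference

Three difficulties remain. First, copying one period takes many periods, so the regress threatens to explode. We have the players compute their scores one logical gate at a time. Each gate can be checked by reading a few digits, and only a random sample of checks is carried out.

Second, the estimates are very noisy, and near the boundary of the payoff set there is little room to reward or punish. Scores must be pooled and truncated, and no signal history may convince an obedient player that the truncation binds.

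Third, the shocks generate the randomization inside the digits. They can do so only if expected payoffs are controlled exactly, since any fixed error would swamp a small enough shock.

## 2 Implications of the Theory

### 2.1 Purification of the Folk Theorem

The method of indifference was introduced by Piccione (2002) and Ely and Välimäki (2002). It was developed by Matsushima (2004), Ely, Hörner, and Olszewski (2005), and Hörner and Olszewski (2006). Sugaya (2022) proves a generic two-player folk theorem when signal sets are sufficiently large. These results concern games without shocks.

The closest work on shocks is Bhaskar, Mailath, and Morris (2008). They show that, for almost all shock distributions, the Ely–Välimäki equilibria cannot be purified with one-period memory, and that completely mixed ones can be purified with infinite memory. Their theorems assume perfect monitoring.

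Other work obtains strict or belief-based incentives in special environments. Sekiguchi (1997), Bhaskar and Obara (2002), and Chen (2010) treat the prisoner's dilemma with almost perfect monitoring. Mailath and Morris (2002) and Mailath and Olszewski (2011) treat almost public monitoring. McLean, Obara, and Postlewaite (2023) prove a folk theorem in uniformly strict equilibria, relative to the pure-action minmax, when players can send public messages. Theorem 1 below needs no messages and covers arbitrary two-player stage games at any level of noise.

### 2.2 Noise and Memory

Shocks combined with limited memory have mostly led to negative results. Bhaskar, Mailath, and Morris (2013) show that they force Markov behavior in sequential games with finite social memory. Pęski (2012) shows that they leave only stage-game equilibria when strategies have a finite past and monitoring is sufficiently connected.

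Our equilibria have bounded memory of private observations. There is no conflict with these results. Noise hides testimony from the player who must corroborate it, and our rank condition keeps apart the beliefs induced by different signals.

### 2.3 Antecedents of the Construction

Several ingredients are borrowed:

- the good and bad states through which each player controls his opponent's payoff, from the papers cited at the start of Section 2.1;
- pooled reviews, from Radner (1985) and Matsushima (2004);
- lotteries that elicit correlated information, from Crémer and McLean (1988), with scoring rules in repeated games going back to Kandori and Matsushima (1998);
- the use of the monitor's own randomization to stop a player from learning his score, from Fong, Gossner, Hörner, and Sannikov (2011) and Sugaya (2022);
- secret trembles that test a monitor, from Rahman (2012);
- hiding and committing to bits over a noisy channel, from Wyner (1975) and Crépeau (1997).

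A computation that checks its own checking is in the spirit of Gács (1986).

### 2.4 Organization of Remaining Sections

Section 3 states the model and results. Section 4 discusses their limits. The proofs are in the Appendix.

## 3 Formal Analysis

### 3.1 Baseline Model

There are two players, and $j$ denotes the opponent of $i$. In each period $t\ge0$, player $i$ chooses an action from a finite set $A_i$, with $|A_i|\ge2$. Given the action profile $a$, signals $(y_1,y_2)$ are drawn from a finite set $Y_1\times Y_2$ according to $m(\cdot|a)$, with marginals $m_i(\cdot|a)$. Player $i$ sees only $y_i$.

Before acting, player $i$ privately observes a shock $z_i^t\in\mathbb R^{A_i}$. His payoff is
$$(1-\delta)\sum_{t\ge0}\delta^t\big[u_i(a^t)+z_i^t(a_i^t)\big],$$
where $|u_i|\le1$. Shocks are independent across players and periods, and $z_i^t$ has distribution $F_i$. We call $(F_1,F_2)$ an **$\varepsilon$-perturbation** if each $F_i$ has a density and is supported in $[-\varepsilon,\varepsilon]^{A_i}$.

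A public randomization device, independent of play, is observed at the start of each period. Players send no messages and learn nothing further from their payoffs.

Player $i$'s **observation** in a period is $x_i=(a_i,y_i)\in X_i=A_i\times Y_i$. Let $M$ be the matrix with entries $M(x_1,x_2)=m(y_1,y_2|a_1,a_2)$. We also write this entry as $M(x_i,x_j)$.

**Assumption 1.** *(i) Every entry of $M$ is positive. (ii) For each $i$ and $a_i$, the distributions $m_i(\cdot|a_i,a_j)$, $a_j\in A_j$, are linearly independent. (iii) $M$ is invertible.*

Part (iii) requires $|X_1|=|X_2|$. In the canonical case $Y_i=A_j$, parts (ii) and (iii) say that certain polynomials in $m$ do not vanish. These polynomials are nonzero under perfect monitoring. Assumption 1 therefore holds for all canonical monitoring structures outside a closed set of measure zero.

In an **equilibrium**, each player's continuation strategy is optimal at each of his histories, given the beliefs implied by Bayes' rule. By part (i), no player can ever be sure that his opponent has deviated. A Nash equilibrium can therefore be turned into an equilibrium with the same outcome, by having each player reoptimize at histories that his own strategy does not reach (Sekiguchi (1997), Kandori and Matsushima (1998)).

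Let $\underline v_i=\min_{a_j}\max_{a_i}u_i(a)$. Let $V^*$ be the interior of the set of $v\in\operatorname{co}u(A)$ such that $v_i\ge\underline v_i$ for both players.

### 3.2 Main Results

**Theorem 1.** *Suppose that Assumption 1 holds and $v\in V^*$. There exist $\bar\delta<1$ and $\bar\varepsilon>0$ such that, for every $\delta\in(\bar\delta,1)$ and every $\bar\varepsilon$-perturbation, there is an equilibrium with payoff $v$. Along its path, strategies are pure and depend on a player's past observations only through a bounded number of recent periods.*

The bound on the shocks does not depend on $\delta$. One may fix the shocks and let the players become patient, or fix the discount factor and let the shocks vanish. The second order of limits gives purification.

**Theorem 2.** *Under the hypotheses of Theorem 1, fix $\delta\in(\bar\delta,1)$. The game without shocks has an equilibrium with payoff $v$ that has the following property. Along any sequence of $\varepsilon$-perturbations with $\varepsilon\to0$, the distribution of actions and signals in the equilibria of Theorem 1 converges to its own, in total variation over every finite horizon.*

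For example, take a prisoner's dilemma in which each player independently misreads his opponent's action with any probability in $(0,1/2)$. Up to a permutation, $M$ is a tensor product of two invertible matrices, and the minmax action is pure. The theorems then cover the whole interior of the feasible and individually rational set.

### 3.3 Reproducible Evidence

Identify $A_i$ with the integers modulo $|A_i|$. The equilibrium makes each period either **free** or **forced** for each player. In a forced period he is instructed to take an action determined by his past observations and the public draws. Instructions are defined at all histories.

**Definition 1.** *A digit of size $K$ of player $i$ occupies $K$ consecutive periods, all free for $j$.*

- *When $i$ **writes** a digit, its value is the sum of his $K$ actions. The first $K-1$ periods are free for him. In the last, he is instructed to make the sum equal to a prescribed value.*
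- *When $i$ **draws** a digit, all $K$ periods are free for him. The public device then selects a uniform element of $A_i$. The value is that element plus the sum of his actions.*

The value of a drawn digit is uniform and independent of the past, whatever the player does.

A player **deviates** if he disregards an instruction in a forced period. A strategy is **obedient** if it never deviates, however it behaves in free periods. It is **compliant** if it is obedient and its actions in free periods are uniform and independent of the past.

Time is divided into **epochs**. An epoch begins with a **settlement**, in which each player computes a master state, $G$ or $B$, from his observations of the previous epoch. This state determines whether his opponent's continuation value is high or low. The rest of the epoch is a **review**, made of many **episodes**, in which the target payoffs are generated.

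## 4 Discussion

The result has limits, and we do not know whether any of them is necessary.

**Monitoring.** Invertibility of $M$ provides estimates whose mean a player cannot update from his own signals. It excludes games with $|X_1|\ne|X_2|$. Games with more than two players are also not covered.

**Public randomization.** The device tells both players, after the fact, which periods to copy. It conveys no information about play, but the proof depends on it.

**Threats and shocks.** Players randomize in only a small fraction of periods, which is why we use the pure-action minmax. Bounded support ensures that no shock overturns an instruction.

**Which equilibria are purified.** Theorem 2 purifies an equilibrium for each target payoff. It does not say whether the particular Ely–Välimäki strategies can be purified under private monitoring.

## A Proof of Theorem 1

Fix $v\in V^*$. Throughout, $j$ is compliant and we study the incentives of $i$. The letter $C$ denotes constants that depend only on the stage game and the monitoring structure. Let $\sigma(G)=1$ and $\sigma(B)=-1$. Parameters are chosen in the following order: $\zeta$ and $N$, then $W$, then $n$, then $\bar\delta$ and $\bar\varepsilon$.

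### A.1 Preliminary Results

Given the public draws, the probability of a pair of histories is the product of $i$'s action probabilities, $j$'s action probabilities, and the signal probabilities. Hence, whatever strategy $i$ uses, his posterior after a history $h_i$ satisfies
$$\Pr(\text{$j$'s observations}\mid h_i)\ \propto\ (\text{$j$'s action probabilities})\times\prod_t M(x_i^t,x_j^t).\tag{1}$$

**Lemma 1.** *(i) For each $g:A\to\mathbb R$ there is $g^\dagger:X_j\to\mathbb R$, linear in $g$, such that $E[g^\dagger(x_j)|a]=g(a)$ for all $a$.*

*(ii) For each $x\in X_i$ there is $\chi_x:X_j\to\mathbb R$ such that, for every $x_i$, the mean of $\chi_x$ under the distribution proportional to $M(x_i,\cdot)$ is $\mathbf 1\{x=x_i\}$.*

*Proof.* These are linear systems, solvable by parts (ii) and (iii) of Assumption 1, respectively. ∎

Let $I$ be a set of periods that belong to digits of $i$. Let $g$ be a function of $i$'s observations in $I$ and of $j$'s observations outside $I$. Define
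$$\widehat g=\sum_{(x^t)_{t\in I}}g\big((x^t)_{t\in I},\cdot\big)\prod_{t\in I}\chi_{x^t}(x_j^t).$$
This is a function of $j$'s observations alone, and $\|\widehat g\|\le C^{|I|}\|g\|$ in the supremum norm.

Suppose that $j$ has not yet acted on his observations in $I$. By (1), given $h_i$, they are independent of each other and of the rest of his history, with distributions proportional to $M(x_i^t,\cdot)$. Therefore
$$E[\widehat g\mid h_i]=E[g\mid h_i].\tag{2}$$

**Lemma 2.** *There is $\lambda\in(0,1)$ such that, for any $K\ge1$ and any $K$ observations of $i$, the function*
$$\Lambda(d)=\sum_{a_j^1+\dots+a_j^K=d}\ \prod_{t=1}^K m_i(y_i^t|a_i^t,a_j^t)$$
*satisfies $\Lambda(d)/\Lambda(d')\le1+C\lambda^K$ for all $d,d'\in A_j$.*

*Proof.* After normalization, $\Lambda$ is the distribution of a sum of $K$ independent elements of $A_j$. By full support, each of their distributions is a mixture that puts a fixed weight $1-\lambda>0$ on the uniform distribution. The sum is uniform whenever one summand is drawn uniformly. Each value thus has a probability between $(1-\lambda^K)/|A_j|$ and $(1-\lambda^K)/|A_j|+\lambda^K$. ∎

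In particular, summing (1) over the periods of a digit of $j$ leaves a factor that varies with the digit's value by a ratio of at most $1+C\lambda^K$.

The next lemma is the inversion of Hotz and Miller (1993). Let $\bar z_i=z_i-Ez_i$.

**Lemma 3.** *For any $\varepsilon$-perturbation there is $\nu_i\in\mathbb R^{A_i}$, with $\|\nu_i\|\le6\varepsilon$, such that the maximizer of $\bar z_i+\nu_i$ is uniformly distributed and $E\max(\bar z_i+\nu_i)=0$.*

*Proof.* The function $\nu\mapsto E\max(\bar z_i+\nu)$ is convex and at least $\max\nu$. Ties have probability zero, so it is differentiable, and its gradient is the vector of choice probabilities. It has a minimizer on $\{\sum_{a_i}\nu(a_i)=0\}$, at which these probabilities are equal. Every action is sometimes chosen, so the coordinates of the minimizer differ by at most $4\varepsilon$. Add a constant to make the expected maximum zero. ∎

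Choose $\zeta>0$ such that the four points $v+7\zeta(\pm1,\pm1)$ lie in $V^*$.

**Lemma 4.** *There are $N$ and pure strategies $\rho_i^G,\rho_i^B$ in the $N$-period game without shocks such that, for both $i$:*

*(i) against $\rho_j^G$, both $\rho_i^G$ and $\rho_i^B$ give $i$ an expected average payoff of at least $v_i+5\zeta$;*

*(ii) against $\rho_j^B$, player $i$'s expected average payoff is at most $v_i-5\zeta$, even if he sees everything that happened in earlier periods.*

*Proof.* For each $s\in\{G,B\}^2$, choose a sequence of action profiles $a^k(s)$ along which each player $i$'s average payoff converges to $v_i+7\zeta\sigma(s_j)$.

Under $\rho_j^{s_j}$, player $j$ first plays action 0 (if $s_j=G$) or 1 (if $s_j=B$) for $\lceil\sqrt N\rceil$ periods. He guesses that $s_i=G$ if the average of $\mathbf 1\{a_i=0\}^\dagger(x_j)$ over these periods exceeds $1/2$, and that $s_i=B$ otherwise. He then follows his part of the sequence for his own state and his guess.

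If $s_j=B$, he also adds up $u_i^\dagger(x_j)$ along the sequence. If the sum over its first $k$ periods ever exceeds $k(v_i-6\zeta)+\zeta N/2$, he minmaxes $i$ for the rest of the game.

Suppose that both players use such strategies. By Kolmogorov's inequality, the probability of a wrong guess or a switch to minmaxing vanishes as $N\to\infty$. This gives (i).

For (ii), optional stopping shows that $i$'s expected payoff from the start of the sequence until the switch, or the end of the game, equals the expected sum of the estimates. After the switch he gets at most $\underline v_i<v_i-6\zeta$ per period. His expected total is therefore at most $N(v_i-6\zeta)+\zeta N/2+o(N)$. ∎

We will use the following comparison several times. Given a strategy $\tau$, let $\tau^\circ$ follow $\tau$ until $\tau$ would deviate, and obey from then on. Run both strategies on the same random draws. They produce the same play except on the event that $\tau$ deviates, and this event is determined by $i$'s own history.

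### A.2 Episodes

Let $W$ be large, and set $K=\lceil\sqrt W\rceil$, $r=\lceil\log_2W\rceil$, and $L=NW$. All digits in an episode have size $K$. A *word* is a string of $r$ digits. For each player, fix injections of $A_i^N$ and $Y_i$ into $A_i^r$, and a surjection of $A_i^r$ onto $\{1,\dots,W\}$.

An episode proceeds as follows, with the players taking turns to produce digits.

1. Each player writes a *state digit*, prescribed to be 0 if his master state is $G$ and 1 otherwise. His state $s_i$ for the episode is $G$ if the digit is 0 and $B$ otherwise.
2. Each player draws a word. If it encodes a sequence in $A_i^N$, he is *deaf*, and this sequence gives his $N$ *nominal actions*. Otherwise, his nominal action in stage $k$ is the one that $\rho_i^{s_i}$ prescribes after the signals he reported in earlier stages.
3. There are $N$ stages. In stage $k$:
   - each player draws a word, which determines a *tremble date* in $\{1,\dots,W\}$, and a digit, which is his *tremble action*;
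   - there follow $W$ *ordinary periods*, forced for both players, in which each plays his nominal action, except that he plays his tremble action at his tremble date;
   - the public device selects one of these periods, $t_k$, uniformly;
   - each player *reports* his signal of period $t_k$ by writing its code word.

A word that is not a code word is *invalid*. It is read as some fixed signal when nominal actions are computed. An episode has $L$ ordinary periods and $O(\sqrt W\log W)$ digit periods.

Let $U$ be the sum of $u_i$ over the ordinary periods, and let $w^{s_j}=v_i+4\zeta\sigma(s_j)$. The episode is *spoiled* if $i$ deviates after his state digit.

**Proposition 1.** *For $W$ large, there are constants $c(s)$ with $\sigma(s_j)c(s)\le0$, and a score $Z$ that depends only on the public draws and on $j$'s observations in the digit periods of the episode, such that:*

*(i) if $i$ is obedient, the distribution of actions in the ordinary periods depends only on $s$, and $EZ=c(s)$;*

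*(ii) at every history $h_i$ that ends an unspoiled episode, $|E[Z|h_i]-c(s)|\le1$;*

*(iii) for every strategy of $i$, $E[U+Z]\le Lw^{s_j}-\Pr(\text{spoiled})$, with equality if the episode is never spoiled;*

*(iv) if $s_j=B$, then $EU\le Lw^B$ for every strategy of $i$.*

*Proof.* **Step 1: payoffs.** Drawn digits have independent uniform values whatever the players do. Under obedience, the distribution of those values and of the observations in ordinary periods thus depends only on $s$. Let $U(s)$ be the resulting mean of $U$, and define $c(s)=Lw^{s_j}-U(s)$.

For any strategy, $EU=W\,E\sum_ku_i(a^{t_k})$, because $t_k$ is uniform and independent of earlier play. Imagine the dates $t_k$ drawn at the outset and concealed. The periods $t_1,\dots,t_N$ then form a play of the $N$-period game.

In this play $j$ follows $\rho_j^{s_j}$ unless he is deaf or trembles at one of these dates. The probability of that is at most $|A_j|^{N-r}+N/W$, which vanishes as $W\to\infty$. The same holds for an obedient $i$. Lemma 4 gives (iv) and the sign of $c(s)$.

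**Step 2: the score.** Player $i$'s digits determine a *claim* $\tilde x^k$ about his observation at $t_k$. It consists of the action that they prescribe at $t_k$ and the signal that he reports. For an invalid report the claim is false, and we set $\chi_{\tilde x^k}=0$.

Let $B_k$ be the event that $j$ is deaf and that his tremble date in stage $k$ is $t_k$. For a number $P$ chosen below, set
$$g=c(s)-P\sum_{k=1}^N\mathbf 1_{B_k}\big(1-\chi_{\tilde x^k}(x_j^{t_k})\big),\qquad Z=\widehat g,$$
where the hat is taken over all periods of $i$'s digits. Player $j$ can recover $s_j$, $B_k$, and $x_j^{t_k}$ from his own digits, so $Z$ has the required form. By (2), we may replace $Z$ by $g$ in expectations.

If $i$ is obedient, his claims are true. Given $B_k$ and $a_i^{t_k}$, the action $a_j^{t_k}$ is uniform. Given $B_k$ and $x_i^{t_k}$, the distribution of $x_j^{t_k}$ is therefore proportional to $M(x_i^{t_k},\cdot)$. Each term of the sum has mean zero, which proves (i). The argument applies whatever happened during the state digits, so it also proves the equality in (iii).

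**Step 3: beliefs.** Fix any history $h_i$ at the end of the episode. Let $\omega$ consist of the values of $j$'s drawn digits and his signals in ordinary periods. Let $\Pr^\circ$ be the distribution of $\omega$ proportional to the product of $M(x_i^t,x_j^t)$ over the ordinary periods.

By (1) and Lemma 2, the true posterior differs from $\Pr^\circ$ only through $O(\log W)$ factors, each constant up to a ratio $1+C\lambda^K$. The total variation distance between the two thus falls faster than any power of $W$, uniformly in $h_i$.

We next bound $\Pr^\circ(B_k)$ from below. Fix $j$'s trembles, a sequence of nominal actions, and a value of his word in step 2 of the episode at which he is not deaf. The signal sequences that lead to these nominal actions have a total weight no greater than the weight of all signal sequences when he is deaf with the same nominal actions. Hence $\Pr^\circ(j\text{ is deaf})\ge1/(1+|A_j|^r)$.

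When $j$ is deaf, summing over his signals leaves the weight $\prod_tm_i(y_i^t|a^t)$. Moving one tremble date changes at most two factors of this product. It follows that $\Pr^\circ(B_k)\ge|A_j|^{-2r}/C\ge W^{-c_0}$, for some constant $c_0$. Set $P=W^{c_0+3}$.

On $B_k$, player $j$'s other actions in ordinary periods do not depend on $x_j^{t_k}$. Under $\Pr^\circ$, the distribution of $x_j^{t_k}$ given $B_k$ is thus proportional to $M(x_i^{t_k},\cdot)$. Consequently,
$$E[Z|h_i]=c(s)-P\sum_k{\Pr}^\circ(B_k)\,\mathbf 1\{\tilde x^k\ne x_i^{t_k}\}+o(1),$$
uniformly in $h_i$ as $W\to\infty$. This proves (ii). It also shows that $E[Z|h_i]\le c(s)+1-W^3$ if some claim is false.

**Step 4: deviations.** Consider the first deviation after the state digit. If it occurs in a report, that claim is false. If it occurs in an ordinary period, this period is selected with probability $1/W$, and the claim about it is then false.

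Compare $\tau$ with the strategy $\tau^\circ$ that obeys from this deviation on. We obtain
$$E_\tau[U+Z]-E_{\tau^\circ}[U+Z]\le\Pr(\text{spoiled})\,(2L+2-W^2).$$
Since $L=NW$, this proves (iii) for $W$ large. ∎

Take $W$ large enough that $\zeta L\ge4$ as well. Let $\bar Z\ge L$ be a bound on $|Z|$.

### A.3 Reviews

A review consists of $Q=nq$ episodes, divided into $n$ groups of $q$ consecutive episodes. Let $U_k$ and $Z_k$ refer to episode $k$. Let $H=QL$ and $b=\zeta H$. In this subsection $s$ is the pair of master states, $\sigma=\sigma(s_j)$, and $w=w^{s_j}$. We condition on both players' histories before the review.

After the review, the public device selects one episode $k_\ell$ uniformly from each group $\ell$. It also supplies a uniform number, which $j$ uses to turn $Z_{k_\ell}$ into a *coin* with values $\pm q\bar Z$ and conditional mean $qZ_{k_\ell}$. Let $\tilde Z$ be the sum of the $n$ coins, and define
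$$R=\begin{cases}\min\{0,\tilde Z-b\}&\text{if }s_j=G,\\ \max\{0,\tilde Z+b\}&\text{if }s_j=B.\end{cases}$$
Equivalently, $R=\tilde Z-\sigma b-\sigma D$, where $D=(\sigma\tilde Z-b)^+$.

Let $V_1$ be the event that some episode is spoiled. Let $V'$ be the event that $i$ deviates anywhere in the review, state digits included. Let
$$\theta=Q\bar Z\exp\big(-n\zeta^2L^2/8\bar Z^2\big).$$

**Proposition 2.** *For $n$ large and any $q$, there are numbers $\Phi(s)$, within $\theta$ of $H(v_i+3\zeta\sigma)$, such that every strategy of $i$ satisfies*
$$E\Big[\sum_kU_k+R\Big]\le\Phi(s)-\Pr(V_1)+\theta\Pr(V'),$$
*with equality for obedient strategies.*

*Proof.* Let $p=\lfloor\zeta H/4\bar Z\rfloor$. Suppose that at most $p$ episodes are spoiled in a history $h_i$. By Proposition 1(ii),
$$\sigma\sum_kE[Z_k|h_i]\le Q+p\bar Z\le b/2.\tag{3}$$
The same bound holds for any initial sequence of episodes containing at most $p$ spoiled ones. By (1), the scores are independent given $h_i$, and hence so are the coins. Hoeffding's inequality and $D\le Q\bar Z$ give $E[D|h_i]\le\theta$.

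Under any obedient strategy, Proposition 1(i) implies that each coin has mean $qc(s)$ given the earlier ones. A coin takes only two values, so the coins are i.i.d. with a distribution that depends only on $s$. Thus $ED$ equals the same number $D(s)\in[0,\theta]$ for all obedient strategies. Their payoff is
$$\Phi(s)=Hw-\sigma b-\sigma D(s).$$
For any other strategy $\tau$, comparison with $\tau^\circ$ gives
$$D(s)-\theta\Pr(V')\le E[D\,\mathbf 1_{\text{not }V'}]\le D(s).\tag{4}$$

**Case 1: $s_j=G$.** Proposition 1(iii) gives $E\sum_k(U_k+Z_k)\le Hw-\Pr(V_1)$. Also $E\tilde Z=E\sum_kZ_k$. The left inequality in (4) completes the proof.

**Case 2: $s_j=B$.** Let $F$ be the event that at least $p$ episodes are spoiled. Let $k^*$ be the $p$-th spoiled episode on $F$, and $k^*=Q$ otherwise. Use the subscripts $\le$ and $>$ for sums up to and after $k^*$. Then
$$\sum_kU_k+R=Hw+b+(U_\le+Z_\le-k^*Lw)+\Xi,$$
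where
$$\Xi=U_>-(Q-k^*)Lw+R-b-Z_\le.$$
By Proposition 1(iii) and optional stopping, the term in parentheses has mean at most $-\Pr(V_1)-(p-1)\Pr(F)$.

Outside $F$, we have $\Xi=\tilde Z-\sum_kZ_k+D$. Given the play, $\tilde Z-\sum_kZ_k$ has mean zero. By (4) and the bound on $E[D|h_i]$,
$$E[\Xi\,\mathbf 1_{\text{not }F}]\le D(s)+\theta\Pr(V').$$

On $F$, use $R\le|\tilde Z-\sum_kZ_k|+(b+Z_\le)^++Z_>^+$ to obtain
$$\Xi\le\Big|\tilde Z-\sum_kZ_k\Big|+(b+Z_\le)^-+\max\{U_>,\,U_>+Z_>\}-(Q-k^*)Lw.$$
Condition on $i$'s history at the end of episode $k^*$, and consider the three parts in turn.

- The first has mean at most $q\bar Z\sqrt n$, since the coins are independent given the play.
- The second has mean at most $\bar Z\sqrt Q$, since $b+Z_\le$ has a nonnegative mean by (3) and the scores are independent.
- By Proposition 1(iii) and (iv), both $U_>-(Q-k^*)Lw$ and $U_>+Z_>-(Q-k^*)Lw$ are sums of increments of size $O(\bar Z)$ with nonpositive conditional means. Each is bounded above by its martingale part, so their maximum has mean at most $O(\bar Z\sqrt Q)$.

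Thus $E[\Xi\,\mathbf 1_F]\le O(\bar Zq\sqrt n)\Pr(F)$. Since $p$ is of order $nq$, this is at most $(p-1)\Pr(F)$ for $n$ large, uniformly in $q$. Adding the bounds proves the claim. ∎

### A.4 Settlements

An **audit** for player $j$ has two parts. The first is a set of digit periods of the preceding epoch. The second is a Boolean circuit, with two-input gates, whose input is the binary code of $j$'s observations in these periods. Our audits will read at most $c_1n$ periods and have at most $n^{c_2}$ gates. The constants $c_1$ and $c_2$ may depend on $W$, but not on $n$, $q$, $\delta$, or the shocks.

At the start of an epoch, the public device selects an audit for each player. The players then take turns writing digits of size $K'$, the least integer such that $\lambda^{K'}\le n^{-2}$. Thus $K'=O(\log n)$. There are two phases.

1. **Copying.** For each period read by either audit, both players write the binary codes of their own observations, one digit per bit.
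2. **Computing.** Each player writes one digit for each gate of his circuit. Its prescribed value is the gate's function of the two digits that feed it, with nonzero values read as 1.

The last digit is the *master digit*. It holds the circuit's output and gives the master state, with 0 meaning $G$ and any other value meaning $B$. In the first epoch nothing is copied and both outputs are 0.

We pad with constant gates so that all settlements have the same length, which is polynomial in $n$. We set $q$ equal to this length. Then $Q$ is polynomial in $n$, and $\theta$ is exponentially small in $n$.

Player $j$ has two kinds of **checks** on $i$.

- For each gate digit and each state digit of $i$ in the epoch, the check is $\widehat g$, where $g$ is the indicator that the digit differs from its prescribed value. This involves at most three digits.
- For each copied period $t$, let $\tilde x^t$ be the observation that $i$'s copy encodes, with $\chi_{\tilde x^t}=0$ if the copy is not a code word. Let $\gamma(a)=E[1-\chi_{x_i}(x_j)\mid a]$. The check is $\widehat g$, where
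$$g=1-\chi_{\tilde x^t}(x_j^t)-\gamma^\dagger(x_j^t).$$

In the second kind of check, $j$ reads $x_j^t$ from his own copy. Every check is therefore a function of public draws and of $j$'s observations in $O(\log n)$ digit periods *of the current epoch*. This closes the regress. Each check is bounded by a polynomial in $n$, and there are polynomially many.

Let $\Psi$ be the sum of the checks. Let $V_2$ be the event that $i$ deviates in the settlement or in a state digit.

**Proposition 3.** *For $W$ and then $n$ large, every strategy of $i$ satisfies $E\Psi\ge\frac12\Pr(V_2)$. If $i$ is obedient in the current epoch, then $E\Psi=0$.*

*Proof.* By (2), the mean of a check of the first kind is the probability that the digit is wrong.

Consider a copied period $t$, and let $h_i$ be $i$'s history at the end of the copying phase. We first show that the posterior of $x_j^t$ is close to the distribution proportional to $M(x_i^t,\cdot)$.

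Player $j$ has written $O(n)$ copy digits. By Lemma 2, their contribution to (1) is constant up to a ratio $1+O(1/n)$. Dropping it leaves the posterior at the end of the preceding epoch. There are two cases.

- If $t$ belongs to a digit of $i$, this posterior is exactly proportional to $M(x_i^t,\cdot)$.
- If $t$ belongs to a digit of $j$, condition on the value of that digit and on $j$'s observations outside it. His behavior in the rest of that epoch depends on the digit only through its value. The weight of $x_j^t$ is then $M(x_i^t,x_j^t)$ times the function $\Lambda$ for the digit's other periods, evaluated at a point that depends on $a_j^t$. By Lemma 2, this last factor is nearly constant.

The total variation error is at most $C\lambda^K+O(1/n)$. For $W$ and $n$ large, $E[\chi_x(x_j^t)|h_i]$ is therefore within $1/4$ of $\mathbf 1\{x=x_i^t\}$ for every $x$.

By (2), the check has the same mean as
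$$\big[\chi_{x_i^t}(x_j^t)-\chi_{\tilde x^t}(x_j^t)\big]+\big[1-\chi_{x_i^t}(x_j^t)-\gamma^\dagger(x_j^t)\big].$$
The first bracket is zero if $i$'s copy is correct. Otherwise its mean given $h_i$ is at least $1/2$. The second bracket has mean zero given $a^t$, by the definition of $\gamma$. It still has mean zero when multiplied by the indicator that $t$ is copied, which depends only on public draws. Summing over the checks proves the proposition. ∎

### A.5 Proof of Theorem 1

Number the periods of an epoch $0,\dots,T-1$, and let $S=\sum_{t<T}\delta^t$. Consider an $\varepsilon$-perturbation. Set $v_i^G=v_i$, $v_i^B=v_i-\zeta$, and $\mu=e^{-\sqrt n}$. We define a reward, show that it makes obedience optimal, and then deliver it through $j$'s next master state.

**Step 1: the reward.** Let $\bar u_i(a)=u_i(a)+Ez_i(a_i)$, and define
$$d=\sum_{t\text{ ordinary}}\big(\delta^t\bar u_i(a^t)-u_i(a^t)\big).$$
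Then $|d|\le\bar d=T(1-\delta^T+\varepsilon)$. By Proposition 1(i), the mean of $d$ under obedience is a number $d(s)$ that depends only on the master states.

For $n$ large, $\theta\le\mu/8$. Given $n$, we restrict $\delta$ and $\varepsilon$ so that
$$2\bar d+4\varepsilon T\le\mu/8.\tag{5}$$

Write $\Phi^*(s_i,s_j)=\Phi(s)+d(s)$. Let $e_B=\widehat g$, where $g$ is the indicator that $i$'s master state is $B$. Player $i$'s reward for the epoch is
$$\begin{aligned}\Gamma={}&R+Sv_i^{s_j}-\Phi^*(G,s_j)-\big(\Phi^*(B,s_j)-\Phi^*(G,s_j)\big)e_B-\mu\Psi\\&-\sum_{t\text{ digit period}}\delta^t\,\bar u_i^\dagger(x_j^t)+\sum_{t\text{ free for }i}\delta^t\,\nu_i^\dagger(x_j^t).\end{aligned}$$

**Step 2: incentives.** Let
$$\mathcal N=\sum_{t<T}\delta^t\big[u_i(a^t)+z_i^t(a_i^t)\big]+\Gamma-Sv_i^{s_j}.$$
By Lemma 1 and (2),
$$\begin{aligned}E\mathcal N={}&E\Big[\sum_kU_k+R-\Phi(s)\Big]+E[d-d(s)]-\mu E\Psi\\&+E\sum_{t\text{ free}}\delta^t(\bar z_i^t+\nu_i)(a_i^t)+E\sum_{t\text{ forced}}\delta^t\bar z_i^t(a_i^t).\end{aligned}$$

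Let $V=V_1\cup V_2$, the event that $i$ deviates in the epoch. The five terms are bounded as follows.

1. The first is at most $-\Pr(V_1)+\theta\Pr(V)$, by Proposition 2.
2. The second is at most $2\bar d\Pr(V)$, by comparison with $\tau^\circ$ from the start of the review.
3. The third is at most $-(\mu/2)\Pr(V_2)$, by Proposition 3.
4. The fourth is at most 0, by Lemma 3.
5. The fifth is at most $4\varepsilon T\Pr(V)$. Indeed, the instructed action is determined before the shock is drawn, so its centered shock has mean zero.

With (5), every strategy of $i$ satisfies
$$E\mathcal N\le-\tfrac\mu4\Pr(V).\tag{6}$$

Let $\tau_i^*$ be the strategy that obeys all instructions and maximizes $\bar z_i^t+\nu_i$ in free periods. It is compliant by Lemma 3, and it makes all five terms zero.

**Step 3: the sign of the reward.** Write $\sigma=\sigma(s_j)$. Apart from $R$ and the constant $Sv_i^{s_j}-\Phi^*(G,s_j)$, the reward is a sum of *local terms* $g_l$. These are the term in $e_B$, the checks multiplied by $-\mu$, and the terms of the last two sums. Each depends on $j$'s observations in $O(\log n)$ digit periods of the epoch.

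Choose bounds $\bar g_l\ge\|g_l\|$ that hold for all $\delta$ and $\varepsilon$ satisfying (5). The coefficient of $e_B$ is at most $2\theta+2\bar d\le\mu$ in absolute value, and $\mu$ falls faster than any power of $n$. We can therefore take
$$\sum_l\bar g_l\le C(T-H)+1$$
for $n$ large. By Proposition 2,
$$-\sigma\big[Sv_i^{s_j}-\Phi^*(G,s_j)\big]\ge2\zeta H-(T-H)-\theta-2\bar d.$$

The number $T-H$ counts digit periods, and
$$\frac{T-H}{H}=O\Big(\frac{\log W}{\sqrt W}\Big)+\frac1{nL}.$$
For $W$ and $n$ large, the signed constant thus exceeds $\sum_l\bar g_l$. Since $-\sigma R=|R|$, we obtain
$$-\sigma\Gamma=|R|+\sum_l(\bar g_l-\sigma g_l)+f_0,\tag{7}$$
where $f_0$ depends only on $s_j$ and public draws. Every term on the right is nonnegative.

**Step 4: delivering the reward.** Let $\bar f$ bound all terms of (7), uniformly in $\delta$ and the shocks. At the start of the next epoch, the public device selects each term with probability
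$$\frac{\bar f(1-\delta)}{\zeta\delta^T},$$
and selects none with the remaining probability. This is feasible for $\delta$ close to 1. The device also draws a uniform $\xi\in[0,1]$ and the variables used to define the coins.

Player $j$'s audit computes the following rule: change master state if a term is selected and its value exceeds $\xi\bar f$, and keep the same state otherwise.

These audits have the sizes required in Section A.4. All public draws are built into the circuit, and $j$'s old master digit is always among its inputs.

- For any term other than $|R|$, the rule is a Boolean function of $O(\log n)$ bits. Any such function has a circuit of size polynomial in $n$.
- For $|R|$, each coin is a function of a number of bits that depends only on $W$. The rule depends only on $s_j$ and the number of positive coins, which can be counted with $O(n^2)$ gates.

None of these sizes depends on $q$, $\delta$, or the shocks, so the choice of $q$ is not circular.

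Let $s_j'$ be the new master state. Given the play of the epoch, (7) shows that the state changes with probability $-\sigma(1-\delta)E[\Gamma\mid\text{play}]/(\zeta\delta^T)$. A change alters $v_i^{s_j}$ by $-\sigma\zeta$. Hence
$$\delta^T\,E\big[v_i^{s_j'}-v_i^{s_j}\big]=(1-\delta)E\Gamma.\tag{8}$$

**Step 5: conclusion.** Index the epochs by $e\ge1$. Multiply (8) by $\delta^{T(e-1)}$ and sum over $e$, using $1-\delta^T=(1-\delta)S$ and the fact that $j$ starts in state $G$. Against a compliant opponent, the payoff from any strategy of $i$ equals
$$v_i+(1-\delta)\sum_{e\ge1}\delta^{T(e-1)}E\mathcal N^e.$$
By (6) this is at most $v_i$, and $\tau_i^*$ attains $v_i$.

The construction applies to both players, with $W$ and $n$ large enough for both. Thus $(\tau_1^*,\tau_2^*)$ is a Nash equilibrium with payoff $v$. As explained in Section 3.1, it has the same outcome as an equilibrium. Its instructions use only observations from the current and preceding epochs.

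Finally, $T$ and $\mu$ do not depend on $\delta$ or on the shocks. Condition (5) and the feasibility requirement of Step 4 therefore hold for all $\delta>\bar\delta$ and $\varepsilon\le\bar\varepsilon$, for suitable $\bar\delta<1$ and $\bar\varepsilon>0$. ∎

## B Proof of Theorem 2

In the game without shocks, use the same construction with $\nu_i=0$ and $\bar u_i=u_i$, and let the players randomize uniformly in free periods. The proof of Theorem 1 applies unchanged and gives an equilibrium with payoff $v$.

Under an $\varepsilon$-perturbation, actions in free periods are also uniform. The episodes, the list of terms in (7), and the probabilities with which those terms are selected are the same. The values of the terms change only through $\bar u_i$, $\nu_i$, and $d(s)$, and hence by $O(\varepsilon)$ uniformly.

Couple the two games by using the same public draws, free actions, and signal noise. As long as they have agreed so far, a selected circuit computes a different Boolean function in the two games only if $\xi\bar f$ lies within $O(\varepsilon)$ of one of the finitely many values of the selected term. For each Boolean function, use the same circuit in both games. The two games then diverge with probability $O(\varepsilon)$ per epoch. This proves convergence in total variation over every finite horizon. ∎
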